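\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{hyperref}
\usepackage[nottoc]{tocbibind}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\h}{h_{\text{top}}}
\newcommand{\vbh}{\vol_{BH}}
\newcommand{\vht}{\vol_{HT}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\id}{id}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title{Minimal rays and the minimal entropy problem\\ for Finsler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
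Let $F$ be a reversible Finsler metric on a closed surface $M$ with $\chi(M)<0$. We prove that its volume entropy and its Busemann--Hausdorff area satisfy $h(F)^2\vbh(F)\geq 2\pi|\chi(M)|$, with equality only for Riemannian metrics of constant curvature. This extends a theorem of Katok, and we also give a sharp version for irreversible metrics. For the Holmes--Thompson volume the answer is the opposite one: in no dimension is a negatively curved locally symmetric metric even a local minimum of the normalized entropy.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $F$ be a Finsler metric on a closed connected manifold $M$ of dimension $n\geq2$. Thus $F$ is positively homogeneous, it is smooth and positive off the zero section, and $F^2$ has positive definite Hessian along the fibers. We call $F$ reversible if $F(-v)=F(v)$. On the universal cover $X$ the metric defines a possibly asymmetric distance $d$. The volume entropy, which goes back to Manning \cite{Ma}, is
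\[ h(F):=\lim_{r\to\infty}\frac1r\log\vol\{y\in X: d(o,y)<r\}, \]
where $o\in X$ and $\vol$ is the lift of any smooth volume on $M$. The topological entropy of the geodesic flow satisfies $\h(F)\geq h(F)$, cf. \cite{GKOS} and appendix A of \cite{AASS}.

For a Riemannian metric $g$ on a surface with $\chi(M)<0$, the work of Katok \cite{Ka} gives
\begin{equation}\label{katok}
h(g)^2\,\vol(g)\geq 2\pi|\chi(M)| ,
\end{equation}
with equality exactly in constant curvature. Besson, Courtois and Gallot \cite{BCG} proved in every dimension that a negatively curved locally symmetric metric minimizes $h(g)^n\vol(g)$. The minimal entropy problem for Finsler metrics, taken up by Verovic \cite{Ve}, asks whether these minima survive when Finsler metrics are admitted. It comes in two versions, since there are two standard volumes. Let $B_x\subset T_xM$ be the unit ball of $F$ and $B_x^*\subset T^*_xM$ the dual ball. Write $|\cdot|$ for Lebesgue measure in local coordinates and $\omega_n$ for the volume of the euclidean unit ball. The Busemann--Hausdorff and Holmes--Thompson volumes are
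\[ \vbh(F)=\int_M\frac{\omega_n}{|B_x|}\,dx,\qquad \vht(F)=\int_M\frac{|B_x^*|}{\omega_n}\,dx . \]

Verovic showed that locally symmetric spaces of higher rank are not minimal among Finsler metrics. He also showed that real hyperbolic metrics are critical points of the normalized entropy, leaving open whether they are minima. Boland and Newberger \cite{BN} extended the inequality of \cite{BCG} at the cost of a factor measuring the eccentricity of the unit balls. On surfaces, comparing a reversible $F$ with the metric given by its John ellipses yields \eqref{katok} for $\vbh$ up to the factor $\pi/4$. Abbondandolo, Alves, Sa\u{g}lam and Schlenk \cite{AASS} obtained bounds with dimensional constants. On surfaces these say that $h(F)^2\vht(F)$ is at least $4|\chi(M)|$ for reversible $F$ and at least $|\chi(M)|$ in general. To our knowledge both versions of the problem have remained open, even for surfaces. Our first result settles the Busemann--Hausdorff version in dimension two.

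\begin{theorem}\label{thm reversible}
Let $F$ be a reversible Finsler metric on a closed surface $M$ with $\chi(M)<0$. Then
\[ h(F)^2\,\vbh(F)\geq 2\pi|\chi(M)| . \]
Equality holds if and only if $F$ is a Riemannian metric of constant curvature.
\end{theorem}

Without reversibility this fails for a trivial reason: adding an exact form to a hyperbolic metric preserves $h$ and lowers $\vbh$. The remedy is to center the unit balls. For $p\in\Int B_x^*$ let $B_x^p=\{v:F(v)-p(v)\leq1\}$, and on a surface set
\[ \vol_*(F):=\int_M\frac{\pi}{\min_p|B^p_x|}\,dx . \]
For reversible $F$ the minimum is attained at $p=0$ and $\vol_*(F)=\vbh(F)$. Hence theorem \ref{thm reversible} is a special case of the following.

\begin{theorem}\label{thm main}
Let $F$ be any Finsler metric on a closed surface $M$ with $\chi(M)<0$. Then
\[ h(F)^2\,\vol_*(F)\geq 2\pi|\chi(M)| . \]
Equality holds if and only if $F=\sqrt g+df$, where $g$ is a Riemannian metric of constant curvature and $f\in C^\infty(M)$. The same statements hold with $\h(F)$ in place of $h(F)$.
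\end{theorem}

Together with Mahler's inequality this improves the bounds of \cite{AASS} on surfaces.

\begin{cor}\label{cor HT}
On a closed surface with $\chi(M)<0$ we have
\[ h(F)^2\,\vht(F)\geq \frac{27}{2\pi}\,|\chi(M)| \]
for every Finsler metric $F$. If $F$ is reversible, the constant $\frac{27}{2\pi}$ can be replaced by $\frac{16}{\pi}$.
\end{cor}

One cannot reach the constant $2\pi$ here. In fact the Holmes--Thompson version of the problem has a negative answer in all dimensions.

\begin{theorem}\label{thm HT}
Let $(M,g_0)$ be a closed locally symmetric manifold of negative curvature. There is a smooth family of reversible Finsler metrics $F_\e$ with $F_0=\sqrt{g_0}$, such that for all small $\e\neq0$
\[ \vht(F_\e)=\vol(g_0),\qquad h(F_\e)\leq\h(F_\e)<h(g_0). \]
\end{theorem}

The proof of theorem \ref{thm main} shares two classical ingredients with the work in which Glasmachers, Knieper, Ogouyandjou and Schr\"oder \cite{GKOS} computed the entropy of the minimal geodesics on a surface. The Morse lemma ties minimal geodesics to the circle at infinity of a hyperbolic background metric, and in dimension two they are ordered. In \cite{GKOS} the order shows that a strip carries no entropy. We use it twice. It makes Busemann functions unique at all but countably many points of the circle, and it shows that the differentials of these functions at a point are the velocities of a closed \emph{convex} curve. The areas of these curves integrate to $|\chi(M)|/2$, and Busemann's isoperimetric inequality \cite{Bu} bounds each of them in terms of $h(F)$. Calibrating a family of measures on the circle by the Euler class is an idea of \cite{BCG}. Cyclically ordered differentials of distance functions were used by Ivanov \cite{Iv} for fillings of discs, and a closely related planar inequality underlies the calibrations of Busemann--Hausdorff area by Burago and Ivanov \cite{BI}.

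The plan of the paper is the following. Section \ref{sec rays} deals with minimal rays and builds a family of measures at infinity. In section \ref{sec surfaces} we prove theorem \ref{thm main}, first the inequality and then the case of equality. Section \ref{sec HT} contains the proofs of corollary \ref{cor HT} and theorem \ref{thm HT}, as well as an explicit example.

\section{Minimal rays and measures at infinity}\label{sec rays}

In this section and the next, $M$ is an oriented surface of genus $\geq2$. We fix a metric $g_0$ of curvature $-1$ and identify $X$ with the Poincar\'e disc. The deck group $\Gamma$ acts on the boundary circle $S^1$, preserving the orientation, and all its orbits there are dense. We abbreviate $h=h(F)$. This number is positive, since $d$ is comparable to the hyperbolic distance. We write $S_xX=\partial B_x$ for the unit circle of $F$ at $x$ and $SX$ for the unit tangent bundle.

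\subsection{The order of minimal rays}

A \emph{ray} is a geodesic $c:[0,\infty)\to X$ with $d(c(s),c(t))=t-s$ for all $s\leq t$. Limits of rays are rays.

\begin{theorem}[Morse lemma, cf. \cite{Mo} and, for Finsler metrics, \cite{Schr}]\label{morse}
There is $r_0>0$ such that every minimizing $F$-geodesic segment in $X$ has hyperbolic Hausdorff distance at most $r_0$ from the $g_0$-segment with the same endpoints.
\end{theorem}

Consequently every ray $c$ has an endpoint $c(\infty)\in S^1$ and is $r_0$-close to the $g_0$-ray from $c(0)$ to $c(\infty)$. Moreover, if minimizing segments or rays converge to a ray $c$, their endpoints converge to $c(\infty)$.

\begin{lemma}\label{order}
Let $x\in X$.
\begin{itemize}
\item[(i)] If three rays from $x$ have distinct endpoints, their initial vectors in $S_xX$ and their endpoints in $S^1$ have the same cyclic order.
\item[(ii)] If two different rays from $x$ end at $\xi$, their initial vectors bound an open arc in $S_xX$ such that every ray starting in this arc ends at $\xi$. This happens for at most countably many $\xi$.
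\end{itemize}
\end{lemma}

\begin{proof}
Two different rays from $x$ do not meet again. Otherwise, switching from one to the other at the meeting point would give a minimizing curve with a corner. Now (i) follows from the Jordan curve theorem. In (ii), the two rays and $\xi$ form a Jordan curve meeting $S^1$ only in $\xi$, and a ray starting into its interior cannot leave it. The arc belonging to $\xi$ contains no endpoint of the arc belonging to $\xi'\neq\xi$, and vice versa. So these arcs are pairwise disjoint, and there are at most countably many.
\end{proof}

For $z\in X$ let $u_z=d(\cdot,z)-d(o,z)$. These functions are uniformly Lipschitz. For $\xi\in S^1$ let $H_\xi$ be the set of all locally uniform limits of $u_{z_k}$ with $z_k\to\xi$. Every $u\in H_\xi$ satisfies $u(x)-u(y)\leq d(x,y)$. A ray $c$ is \emph{calibrated} by $u$ if $u(c(t))=u(c(0))-t$ for all $t\geq0$. Taking limits of segments from $x$ to $z_k$, we see that from every $x$ there is a ray which is calibrated by $u$ and ends at $\xi$.

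For $v\in S_xX$ let $P_v$ be the unique covector in $B_x^*$ with $P_v(v)=1$. The map $v\mapsto P_v$ is an orientation preserving homeomorphism $\partial B_x\to\partial B_x^*$. If $u$ is differentiable at $x$ and $c$ is a calibrated ray from $x$, then $-du_x\leq F$ and $-du_x(\dot c(0))=1$. Hence
\begin{equation}\label{gradient}
-du_x=P_{\dot c(0)} .
\end{equation}

The next lemma is contained in a theorem of Schr\"oder \cite{Schr}, who shows that only fixed points of elements of $\Gamma$ can be exceptional. We include a short proof of the weaker statement.

\begin{lemma}\label{unique}
For all $\xi$ outside a countable set $\Xi\subset S^1$, the set $H_\xi$ consists of a single function $b_\xi$.
\end{lemma}

\begin{proof}
Fix a countable dense set $D\subset X$. By \ref{order} there is a countable set $\Xi$ such that for $\xi\notin\Xi$ exactly one ray leads from each point of $D$ to $\xi$. This ray is calibrated by all functions in $H_\xi$. Passing to limits, we find from every $x\in X$ a ray calibrated by all functions in $H_\xi$. By \eqref{gradient} any two of these functions have the same differential almost everywhere. Since they are Lipschitz and vanish at $o$, they coincide.
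\end{proof}

\subsection{Patterson's measure}

\begin{prop}\label{patterson}
There is a probability measure $\nu$ on $S^1$, without atoms and with full support, such that the measures
\[ d\mu_x(\xi):=e^{-hb_\xi(x)}\,d\nu(\xi),\qquad x\in X, \]
satisfy $\gamma_*\mu_x=\mu_{\gamma x}$ for all $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
We follow Patterson \cite{Pa}. The number $h$ is the exponent of convergence of $\sum_\gamma e^{-sd(o,\gamma o)}$. Choose a positive nondecreasing function $\Lambda$ with $\Lambda(t+1)/\Lambda(t)\to1$ as $t\to\infty$, such that
\[ Z_s=\sum_{\gamma\in\Gamma}\Lambda(d(o,\gamma o))\,e^{-sd(o,\gamma o)} \]
tends to infinity as $s\searrow h$. For $s>h$ the finite measures
\[ \mu_{x,s}=\frac1{Z_s}\sum_{\gamma\in\Gamma}\Lambda(d(x,\gamma o))\,e^{-sd(x,\gamma o)}\,\delta_{\gamma o} \]
satisfy $\gamma_*\mu_{x,s}=\mu_{\gamma x,s}$. Embed $X$ into $(X\cup S^1)\times C(X)$ by $z\mapsto(z,u_z)$. The closure $Y$ is compact, the action of $\Gamma$ extends to it, and $Y\setminus X$ consists of the pairs $(\xi,u)$ with $u\in H_\xi$. Along a sequence $s\searrow h$ the measures $\mu_{o,s}$ converge to a probability $\hat\nu$ on $Y\setminus X$. Along the same sequence $\mu_{x,s}$ converges to $e^{-hu(x)}d\hat\nu(\xi,u)$, so these limits are equivariant. Their total mass $m(x)$ is continuous and $\Gamma$-invariant, hence bounded.

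Let $\nu$ be the projection of $\hat\nu$ to $S^1$, and let $c$ be a ray from $o$ to $\xi$. Each $u\in H_\xi$ calibrates some ray from $o$ to $\xi$, which by \ref{morse} is $2r_0$-close to $c$. Thus $u(c(t))\leq -t+C$ with $C$ independent of $u$ and $t$, and
\[ m(c(t))\geq e^{h(t-C)}\,\nu(\{\xi\}) . \]
It follows that $\nu$ has no atoms. In particular $\nu(\Xi)=0$, so the limit measures project to the $\mu_x$ in the statement. The support of $\nu$ is $\Gamma$-invariant and therefore equal to $S^1$.
\end{proof}

We keep the notation $m(x)=\mu_x(S^1)$. This is a positive Lipschitz function on $M$ with $m(o)=1$.

\section{The two-dimensional case}\label{sec surfaces}

It suffices to prove theorem \ref{thm main} for orientable surfaces. Indeed, passing to the orientation cover preserves the entropies and doubles $\vol_*$ and $\chi$. If the lifted metric is $\sqrt g+df$, then its even part $\sqrt g$ and its odd part $df$ descend to $M$, and so does $f$ after averaging.

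We first record some properties of $\vol_*$. In polar coordinates,
\[ |B_x^p|=\frac12\int_{|e|=1}\big(F(e)-p(e)\big)^{-2}\,de . \]
This function of $p$ has positive definite Hessian and tends to infinity at $\partial B_x^*$. It therefore has a unique minimum $s(x)$, the Santal\'o point of $B_x^*$, and $s$ is a smooth 1-form on $M$. The vanishing of the first derivative says that $B_x^{s(x)}$ has its centroid at the origin. If $F$ is reversible, then $s=0$. Adding a 1-form to $F$ does not change $\vol_*(F)$.

\subsection{An area form on measures}

Cut $S^1$ at a point $\xi_0$ and order the resulting interval counterclockwise. For finite signed measures $\alpha,\beta$ without atoms and of total mass zero, put $\hat\alpha(\xi)=\alpha(\xi_0,\xi)$, $\hat\beta(\xi)=\beta(\xi_0,\xi)$ and
\[ \omega(\alpha,\beta):=\frac12\iint\sgn(\xi'-\xi)\,d\alpha(\xi)\,d\beta(\xi')=\frac12\int\big(\hat\alpha\,d\beta-\hat\beta\,d\alpha\big). \]
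This is the signed area enclosed by the closed plane curve $(\hat\alpha,\hat\beta)$. Changing $\xi_0$ translates the curve. So the alternating form $\omega$ does not depend on $\xi_0$, and it is $\Gamma$-invariant.

\begin{definition}
A family $(\rho_x)_{x\in X}$ of probability measures on $S^1$ is admissible if $\gamma_*\rho_x=\rho_{\gamma x}$ for all $\gamma\in\Gamma$, and $d\rho_x(\xi)=f_\xi(x)\,d\lambda(\xi)$ for a fixed finite measure $\lambda$ without atoms. Here the functions $f_\xi$ are required to be bounded and Lipschitz on compact subsets of $X$, uniformly in $\xi$.
\end{definition}

By the theorems of Rademacher and Fubini, almost every $x$ is a point of differentiability of $f_\xi$ for $\lambda$-almost all $\xi$. At such a point $x\mapsto\rho_x$ is differentiable in total variation, and its derivative $\partial_v\rho=df_\xi(v)\,d\lambda(\xi)$ has total mass zero. Thus
\[ \Om^\rho(v,w):=\omega(\partial_v\rho,\partial_w\rho) \]
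defines a bounded measurable 2-form on $M$.

\begin{lemma}\label{euler}
For every admissible family we have $\int_M\Om^\rho=\frac12|\chi(M)|$.
\end{lemma}

\begin{proof}
Let $\rho,\rho'$ be admissible, with densities $f_\xi,f'_\xi$ with respect to a common measure $\lambda$. The bounded 1-form
\[ \tau(v):=\omega(\rho_x-\rho'_x,\ \partial_v\rho+\partial_v\rho') \]
is $\Gamma$-invariant. For Lipschitz functions $a,b$ we have $d(a\,db)=da\wedge db$ in the sense of distributions. Apply this to $a=f_\xi-f'_\xi$ and $b=f_{\xi'}+f'_{\xi'}$, and integrate against $\frac12\sgn(\xi'-\xi)\,d\lambda(\xi)\,d\lambda(\xi')$. Since $\omega$ is alternating, we obtain
\begin{align*}
d\tau(v,w)&=\omega\big(\partial_v(\rho-\rho'),\partial_w(\rho+\rho')\big)-\omega\big(\partial_w(\rho-\rho'),\partial_v(\rho+\rho')\big)\\
&=2\,\Om^\rho(v,w)-2\,\Om^{\rho'}(v,w).
\end{align*}
Hence $\int_M\Om^\rho$ does not depend on the family.

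Now take for $\rho_x$ the visual measures of $g_0$, whose densities are the Poisson kernels. Then $\partial_v\rho=g_0(v,e_\xi)\,d\rho_x(\xi)$, where the unit vector $e_\xi$ points from $x$ to $\xi$ and is uniformly distributed. For a positive orthonormal basis $v,w$, the curve defining $\Om^\rho(v,w)$ is a positively oriented circle of length $1$. So $\Om^\rho$ is $\frac1{4\pi}$ times the hyperbolic area form, and the Gauss--Bonnet theorem gives the claim.
\end{proof}

\subsection{Lower bound}

From now on $\rho_x=\mu_x/m(x)$, with $\mu_x$ from \ref{patterson}, and $\Om=\Om^\rho$. Call $x$ \emph{regular} if $b_\xi$ is differentiable at $x$ for $\nu$-almost all $\xi$. For such $x$ and $\xi$ let $v_\xi\in S_xX$ be the initial vector of the calibrated ray to $\xi$. Almost every point is regular.

We parametrize $S_xX$ counterclockwise by $\theta\in\R/\Z$, proportionally to the area of sectors. In oriented coordinates this means
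\begin{equation}\label{theta}
\det(v,\partial_\theta v)=2|B_x|,\qquad\text{and hence}\qquad P_v=\frac{\det(\,\cdot\,,\partial_\theta v)}{2|B_x|}.
\end{equation}
The parameter is unique up to an additive constant, so $d\theta$ is a canonical probability measure on $S_xX$.

\begin{lemma}\label{isoperimetric}
At a regular point $x$ the covector $\bar p=h^{-1}d\log m$ lies in $\Int B_x^*$, and
\[ 0<\Om_x\leq\frac{h^2}{4|B_x^{\bar p}|}\,dx_1\wedge dx_2 . \]
If $\bar p=0$ and equality holds, then $\xi\mapsto v_\xi$ maps $\rho_x$ to $d\theta$.
\end{lemma}

\begin{proof}
Write $p_\xi=P_{v_\xi}$, which is $-db_\xi$ by \eqref{gradient}. Differentiating the densities gives
\[ \bar p=\int p_\xi\,d\rho_x(\xi),\qquad \partial_w\rho=h\,(p_\xi-\bar p)(w)\,d\rho_x(\xi). \]
The map $\xi\mapsto p_\xi\in\partial B_x^*$ is injective, $\rho_x$ has no atoms and $B_x^*$ is strictly convex. Thus $\bar p$ is an interior point.

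Use $t=\rho_x(\xi_0,\xi)\in[0,1]$ as a parameter on $S^1$, and consider the closed Lipschitz curve $y$ in $T_x^*X$ with
\[ y'(t)=h\,(p_\xi-\bar p). \]
By definition, $\Om_x(\partial_1,\partial_2)$ is the signed area enclosed by $y$. By \ref{order} (i), $p_\xi$ moves monotonically around $\partial B_x^*$, so the direction of $y'$ turns counterclockwise and at most once around. Therefore $y$ is a positively oriented convex curve. Rotating it counterclockwise by a right angle, we obtain the boundary of a convex body $D\subset T_xX$ with $|D|=\Om_x(\partial_1,\partial_2)$. The outer normal of $D$ times the length element is $y'(t)\,dt$.

The body $C=B_x^{\bar p}$ is the polar of $B_x^*-\bar p$, so its support function equals $1$ at each $p_\xi-\bar p$. The mixed area of $D$ and $C$ is thus
\[ V(D,C)=\frac12\int_0^1\max_{w\in C}\,y'(t)(w)\,dt=\frac h2 . \]
Minkowski's inequality states that $V(D,C)^2\geq|D|\,|C|$, with equality only if $D$ and $C$ are homothetic, cf. \cite{Schn}. This is the asserted estimate.

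Suppose that $\bar p=0$ and that equality holds. Then $D$ is a translate of $cB_x$, where $c=h/(2|B_x|)$. By \eqref{theta}, the outer normal of $cB_x$ times the length element is $hP_v\,d\theta$. The two bodies have the same surface area measure. Since a point of $\partial B_x^*$ is determined by its direction, the distribution of $v_\xi$ is $d\theta$.
\end{proof}

\begin{proof}[Proof of the inequality in \ref{thm main}]
By \ref{euler} and \ref{isoperimetric},
\begin{equation}\label{chain}
\frac{|\chi(M)|}2=\int_M\Om\leq\frac{h^2}4\int_M\frac{dx}{|B_x^{\bar p(x)}|}\leq\frac{h^2}4\int_M\frac{dx}{|B_x^{s(x)}|}=\frac{h^2}{4\pi}\vol_*(F).
\end{equation}
Since $\h(F)\geq h$, the inequality also holds for $\h(F)$.
\end{proof}

\subsection{The case of equality}

Adding an exact form to a Finsler metric changes the distance by a bounded amount and the geodesic flow by a conjugacy. It preserves $h$, $\h$ and $\vol_*$. So the metrics $\sqrt g+df$ with $g$ of constant curvature give equality for both entropies. Equality for $\h$ implies equality for $h$, and it remains to prove the following.

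\begin{prop}\label{rigidity}
If $h^2\vol_*(F)=2\pi|\chi(M)|$, then $F=\sqrt g+df$, where $g$ has constant curvature $-h^2$.
\end{prop}

\begin{proof}
Both inequalities in \eqref{chain} are equalities. In particular $d\log m=hs$ almost everywhere, so $\log m$ is smooth and $s$ is exact. We replace $F$ by the Finsler metric $F-s$, which again gives equality and has Santal\'o point $0$, and we repeat the construction. For the new metric we have:
\begin{itemize}
\item each $B_x$ has its centroid at the origin;
\item $m\equiv1$, so that $\rho_x=\mu_x$;
\item for almost all $x$, the map $\xi\mapsto v_\xi$ sends $\mu_x$ to $d\theta$.
\end{itemize}
We show that this metric is Riemannian of curvature $-h^2$.

\underline{Step 1.} (all geodesics are minimal) For almost every $x$ the vectors $v_\xi$ are dense in $S_xX$. Since limits of rays are rays, every $v\in SX$ is the initial vector of a ray. The endpoint map $e:SX\to S^1$ is continuous. It sends the measure $d\theta$ on $S_xX$ to $\mu_x$ for almost all $x$, hence for all $x$. As $\mu_x$ has no atoms, \ref{order} shows that $e:S_xX\to S^1$ is an orientation preserving homeomorphism. Denote its inverse by $\xi\mapsto V_\xi(x)$; it is continuous in $(x,\xi)$. For $\xi\notin\Xi$ we have $db_\xi=-P_{V_\xi}$ almost everywhere by \eqref{gradient}. So $b_\xi$ is $C^1$ and this identity holds everywhere.

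\underline{Step 2.} (a connection form) Choose the origin of the parameter in \eqref{theta} smoothly in $x$, so that $\theta:SX\to\R/\Z$ is smooth. For $v=(x,\theta)$ define covectors at $x$ by
\[ P_\theta=P_v,\qquad A_\theta=\frac{\det(\,\cdot\,,v)}{2|B_x|}. \]
Then $\partial_\theta A_\theta=P_\theta$ and $A_\theta(v)=0$. We also regard them as 1-forms $P,A$ on $SX$. Let $G$ be the generator of the geodesic flow $\phi^t$, and put $\Theta_\xi(x)=\theta(V_\xi(x))$. By step 1, for any $\eta,\xi\in S^1$,
\[ \Theta_\xi(x)-\Theta_\eta(x)=\mu_x(\eta,\xi)\mod1 , \]
where $(\eta,\xi)$ is the counterclockwise arc. The right hand side is $C^1$ in $x$, with differential
\[ h\int_{(\eta,\xi)}P_{V_\zeta(x)}\,d\mu_x(\zeta)=h\int_{\Theta_\eta}^{\Theta_\xi}P_\theta\,d\theta=h\,(A_{\Theta_\xi}-A_{\Theta_\eta}). \]

Fix $\eta$. Given $v\in S_xX$, let $c$ be its geodesic and $\xi=e(v)$. Then $\Theta_\xi(c(t))=\theta(\dot c(t))$ and $A_{\Theta_\xi}(v)=0$. Hence $\Theta_\eta\circ c$ is $C^1$, and
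\[ \frac d{dt}\Big|_{t=0}\Theta_\eta(c(t))=(G\theta)(v)+hA_{\Theta_\eta(x)}(v). \]
The right hand side is locally bounded on $SX$, so $\Theta_\eta$ is locally Lipschitz. At each point $x$ where it is differentiable, the formula shows that $G\theta$ agrees on $S_xX$ with a linear form. By continuity this is true for all $x$. So there is a smooth 1-form $a$ on $X$ with $(G\theta)(v)=a(v)$, and
\[ d\Theta_\eta=a+hA_{\Theta_\eta} \]
almost everywhere. It follows that $\Theta_\eta$ is $C^1$, and then that it is smooth.

The 1-form $\sigma=d\theta-a$ on $SX$ does not depend on the origin of $\theta$, so it is $\Gamma$-invariant. It satisfies $\sigma(G)=0$ and $\sigma(\partial_\theta)=1$. We have shown that $\sigma=hA$ on the graph of each $V_\eta$, and these graphs fill $SX$.

\underline{Step 3.} (structure equations) The forms $P,A,\sigma$ are a coframe with $P(G)=1$ and $A(G)=\sigma(G)=0$. We claim that there is a smooth function $\kappa$ on $SM$ with
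\begin{equation}\label{structure}
dP=\kappa\,A\wedge\sigma,\qquad dA=\sigma\wedge P,\qquad d\sigma=-h^2\,P\wedge A .
\end{equation}
The first equation holds because $G$ is the Reeb field of the Hilbert form $P$, i.e. $dP(G,\cdot)=0$. Next,
\[ P\wedge A=-\frac{dx_1\wedge dx_2}{2|B_x|} \]
comes from $X$. Hence $d\sigma=-da=K\,P\wedge A$ for a function $K$ on $X$. Writing $d_X$ for the exterior derivative at fixed $\theta$, we have
\[ dA=\sigma\wedge P+Q\,P\wedge A,\qquad\text{where}\quad Q\,P\wedge A=d_XA_\theta+a\wedge P_\theta . \]
Now $\int_0^1P_\theta\,d\theta=0$. Also $\int_0^1A_\theta\,d\theta=0$, since $\int_0^1v\,d\theta$ is $3/2$ times the centroid of $B_x$. Thus $Q$ has mean zero on each fiber. On the other hand, restricting $d(\sigma-hA)$ to the graph of $V_\eta$ gives
\[ 0=(K-hQ+h^2)\,P\wedge A . \]
So $Q$ is constant on the fibers. We conclude that $Q=0$ and $K=-h^2$, which proves \eqref{structure}.

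\underline{Step 4.} (the unit balls are ellipses) By \eqref{structure} we have $0=ddP=d\kappa\wedge A\wedge\sigma$, so $G\kappa=0$. Put $\beta_\pm=\sigma\mp hA$ and write $d\kappa=k_+\beta_++k_-\beta_-$. From \eqref{structure} we get $L_G\beta_\pm=\pm h\beta_\pm$ for the Lie derivative. The invariance of $d\kappa$ under the flow therefore means
\[ k_\pm\circ\phi^t=e^{\mp ht}k_\pm\qquad\forall\,t\in\R . \]
The functions $k_\pm$ are bounded on $SM$, so they vanish and $\kappa$ is constant. Inserting $\partial_\theta$ into the first equation of \eqref{structure} gives $\partial_\theta P_\theta=-\kappa A_\theta$, that is, $\partial_\theta^2v=-\kappa v$. Hence every $S_xX$ is an ellipse centered at the origin, and $F$ is Riemannian.

Now $2\pi\theta$ is the angle, and $2\pi\sigma$ is the Levi-Civita connection form, since the difference of the two is a 1-form on $X$ vanishing on all unit vectors. By \eqref{structure}, $d(2\pi\sigma)$ is $h^2$ times the area form. So the curvature is $-h^2$.
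\end{proof}

\section{The Holmes--Thompson volume}\label{sec HT}

\subsection{Bounds on surfaces}

\begin{proof}[Proof of \ref{cor HT}]
Mahler \cite{Mah} proved that a plane convex body $C$ with $0\in\Int C$ and its polar satisfy $|C|\,|C^\circ|\geq c$, where $c=27/4$ in general and $c=8$ if $C=-C$. For $C=B_x^{s(x)}$ the polar is a translate of $B_x^*$. Hence $\vht(F)\geq c\,\pi^{-2}\vol_*(F)$, and \ref{thm main} gives the claim.
\end{proof}

For reversible metrics this lower bound is $16/\pi\approx5.09$, while hyperbolic metrics give $2\pi\approx6.28$. The next example shows that there is a definite gap below $2\pi$. It uses the description of length and area by systems of walls, for which we refer to Cossarini \cite{Cos}.

\begin{prop}\label{pentagon}
Every closed orientable surface $M$ of genus $\geq2$ carries a reversible Finsler metric with $h(F)^2\vht(F)<5.9\,|\chi(M)|$.
\end{prop}

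\begin{proof}
Passing to finite covers, it is enough to treat genus $2$. Let $W$ be generated by the reflections $s_1,\dots,s_5$ in the consecutive sides of a right-angled hyperbolic pentagon. Its growth series is $(1+t)^2/(1-3t+t^2)$, so its exponential growth rate is $h_1=\log\frac{3+\sqrt5}2$. Map $W$ onto $(\Z/2)^3$ by sending $s_1,\dots,s_5$ to $e_1,e_2,e_1,e_2,e_3$. This map is injective on point stabilizers, so its kernel acts freely, and the kernel preserves the orientation. The quotient surface is tiled by $8$ pentagons with $20$ edges and $10$ vertices. It has genus $2$.

For each line $H$ of the tiling of $X$, let $\varphi_H:X\to[0,1]$ be a smooth monotone function of the signed distance to $H$, equal to $0$ and $1$ on the two sides of a thin collar. Use the same symmetric profile for all $H$. Then $F_1=\sum_H|d\varphi_H|$ is a continuous $W$-invariant family of seminorms. Let $o$ be the center of the pentagon. The $F_1$-length of a curve from $o$ to $wo$ is at least the number of lines separating these points, which is the word length of $w$. Therefore $h(F)\leq h_1$ for every Finsler metric $F\geq F_1$.

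The dual ball of $F_1$ has positive area only where two collars cross, and there this area is $4|d\varphi_H\wedge d\varphi_{H'}|$. So each vertex contributes $4/\pi$ to the Holmes--Thompson area, and $\vht(F_1)=40/\pi$. Approximating $F_1$ uniformly from above by reversible Finsler metrics, we obtain the claim from $20h_1^2/\pi=5.896\ldots$
\end{proof}

\subsection{Second variation in any dimension}

Let $(M,g_0)$ be as in theorem \ref{thm HT} and $h_0=h(g_0)=\h(g_0)$. Denote by $N$ the unit cotangent bundle, by $\lambda$ its canonical contact form and by $\iota:N\to N$ the map $p\mapsto-p$. The geodesic flow $\phi^t$ is generated by the Reeb field $G$. It is Anosov, and the normalized Liouville measure $L$ is its measure of maximal entropy. We have $\ker\lambda=E^s\oplus E^u$, where both bundles are Lagrangian for $d\lambda$. There are $C,c>0$ such that $D\phi^t|E^s$ and $D\phi^{-t}|E^u$ have norm at most $Ce^{-ct}$ for $t\geq0$.

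For $f\in C^\infty(N)$ let $Y_f=Y^s_f+Y^u_f$ be the section of $\ker\lambda$ with $d\lambda(Y_f,\cdot)=df$ on $\ker\lambda$. Set
\[ I(f):=2\int_0^\infty\!\!\int_Nd\lambda\big((\phi^t)^*Y^u_f,\,Y^s_f\big)\,dL\,dt . \]
For small $\e$ the hypersurface $\{e^{\e f(p)}p:p\in N\}$ is fiberwise strongly convex. So it is the unit cotangent bundle of a Finsler metric $F_\e$, which is reversible if $f\circ\iota=f$. The geodesic flow of $F_\e$ is conjugate to the flow of the Reeb field $G_\e$ of $e^{\e f}\lambda$, and
\begin{equation}\label{volume}
\vht(F_\e)=\vol(g_0)\int_Ne^{n\e f}\,dL .
\end{equation}

We use two standard facts on Anosov flows, cf. \cite{LMM}, \cite{KKPW}, \cite{Co} and \cite{PP}.
\begin{itemize}
\item[(a)] There are homeomorphisms $\Psi_\e$ of $N$, differentiable along $G$, and positive functions $a_\e$ with $\Psi_0=\id$, $a_0=1$ and
\[ G\Psi_\e=a_\e\cdot G_\e\circ\Psi_\e . \]
The maps $\Psi_\e$, $G\Psi_\e$ and $a_\e$ depend smoothly on $\e$ in a H\"older norm.
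\item[(b)] The entropy of $G_\e$ is the unique number $r$ with $\Pr(-ra_\e)=0$, where $\Pr$ is the pressure for $\phi^t$. The pressure is analytic on each H\"older space. At a constant function its first derivative is integration against $L$. Its second derivative there is the variance $\Var$, a bounded quadratic form which is unchanged by adding constants or coboundaries.
\end{itemize}
Within the Riemannian metrics, the second variation of entropy at a hyperbolic metric was studied by Flaminio \cite{Fl}. For Finsler deformations we obtain the following formula.

\begin{lemma}\label{second variation}
Assume $\int f\,dL=0$ and let $E(\e)=\log\big(\h(F_\e)^n\vht(F_\e)\big)$. Then $E'(0)=0$ and
\[ \frac1nE''(0)=h_0\Var(f)+(n-1)\int_Nf^2\,dL-I(f). \]
\end{lemma}

\begin{proof}
Primes denote derivatives in $\e$ at $\e=0$. Differentiating the equations defining the Reeb field gives $G'=-fG+Y_f$. Write $\Psi'=Z+zG$ with $Z\in\ker\lambda$. Differentiating (a) gives $[G,\Psi']=a'G+G'$, that is,
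\[ a'=f+Gz,\qquad[G,Z]=Y_f . \]
Since $Z$ is bounded, the second equation yields
\[ Z^u=-\int_0^\infty(\phi^t)^*Y_f^u\,dt,\qquad Z^s=\int_0^\infty(\phi^{-t})^*Y_f^s\,dt . \]
We have $df(Z)=d\lambda(Y_f^s,Z^u)+d\lambda(Y_f^u,Z^s)$. As $L$ and $d\lambda$ are invariant under the flow, each of the two terms integrates to $I(f)/2$. Thus $\int df(Z)\,dL=I(f)$.

Let $\gamma$ be a periodic orbit of $G$. The orbit $\gamma_\e=\Psi_\e(\gamma)$ of $G_\e$ has period $\ell(\e)=\int_\gamma a_\e\,dt=\int_{\gamma_\e}e^{\e f}\lambda$. Reeb orbits are critical points of the action, so
\[ \frac{d\ell}{d\e}=\int_{\gamma_\e}f\,dt=\int_\gamma(f\circ\Psi_\e)\,a_\e\,dt . \]
Differentiating once more,
\[ \int_\gamma a''\,dt=\int_\gamma\big(df(Z)+z\,Gf+f(f+Gz)\big)\,dt=\int_\gamma\big(df(Z)+f^2\big)\,dt . \]
The measure $L$ is a weak limit of periodic measures. Hence
\[ \int a''\,dL=I(f)+\int f^2\,dL . \]

Let $r(\e)=\h(F_\e)$. Differentiating $\Pr(-r(\e)a_\e)=0$ gives $r'=-h_0\int f\,dL=0$, and then
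\[ r''=h_0^2\Var(f)-h_0\int a''\,dL . \]
By \eqref{volume}, $\log\vht(F_\e)$ has first derivative $0$ and second derivative $n^2\int f^2\,dL$. The formula follows.
\end{proof}

\begin{proof}[Proof of \ref{thm HT}]
It suffices to find an $\iota$-invariant $f$ of mean zero with $E''(0)<0$, and to rescale the metrics $F_\e$ to constant volume. We shall take a rapidly oscillating function, for which $I(f)$ dominates the other terms.

\underline{Step 1.} (choice of a phase) Let $p_0\in N$ be a non-periodic point. Its orbit is disjoint from that of $\iota p_0$, since $\iota\phi^t=\phi^{-t}\iota$ and $\iota$ has no fixed point. Let $\Sigma$ be a small disc through $p_0$ transverse to $G$, so that
\[ U=\{\phi^ty:y\in\Sigma,\ |t|<1\} \]
is a flow box disjoint from $\iota U$. On $U$ we have $dL=dL_\Sigma\,dt$ for a smooth measure $L_\Sigma$. Choose a smooth function $\psi$ on $U$, constant along orbits, such that
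\[ q:=d\lambda(Y^u_\psi,Y^s_\psi) \]
equals $2$ at $p_0$. This is possible because $Y_\psi(p_0)$ can be prescribed and $d\lambda$ pairs $E^u$ with $E^s$ nondegenerately. Within $U$, the fields $Y^s_\psi,Y^u_\psi$ and the function $q$ are invariant under the flow. After shrinking $\Sigma$ we may assume that $q\geq1$ and that $Y_\psi$ is bounded on $U$. In particular $d\psi\neq0$. Extend $\psi$ to $\iota U$ by $\psi\circ\iota=\psi$. Since $\iota^*\lambda=-\lambda$ and $\iota$ exchanges $E^s$ and $E^u$, we have $q\circ\iota=q$.

\underline{Step 2.} (the test functions) Let $T$ be large. Shrink $\Sigma$ further, so that an orbit leaving $U\cup\iota U$ needs time at least $T$ to come back. Take smooth compactly supported functions $w_0\neq0$ on $\Sigma$ and $w_1\geq0$ on $(-1,1)$ with $\int w_1=1$, where $w_1$ does not depend on $T$. Put $w(\phi^ty)=w_0(y)w_1(t)$ on $U$, extend $w$ to $\iota U$ by symmetry and by zero elsewhere, and set
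\[ f_k=w\cos(k\psi)-\int_Nw\cos(k\psi)\,dL . \]
As $k\to\infty$ we have $\int f_k^2\,dL=O(1)$. The $C^{1/2}$-norm of $f_k$ is $O(\sqrt k)$, so $\Var(f_k)=O(k)$ by (b). Moreover
\[ Y_{f_k}=-k\,w\sin(k\psi)\,Y_\psi+O(1). \]

\underline{Step 3.} (estimate of $I(f_k)$) The term $O(1)$ contributes $O(k)$ to $I(f_k)$. For the leading term we split the integral over the pairs $(p,\phi^tp)$ into two parts. The pairs lying on the same passage through $U$ or $\iota U$ contribute
\[ 2k^2\int_\Sigma w_0^2\,q\,\sin^2(k\psi)\,dL_\Sigma=k^2\int_\Sigma w_0^2\,q\,dL_\Sigma+o(k^2). \]
All other pairs in the support of the integrand have $t\geq T$. By the contraction of $E^u$ in backward time and the Cauchy--Schwarz inequality, their contribution is at most
\[ C'e^{-cT}k^2\int_\Sigma w_0^2\,dL_\Sigma \]
in absolute value, with $C'$ independent of $T$, $w_0$ and $k$. Fix $T$ with $C'e^{-cT}<1$. Then $\liminf_{k\to\infty}I(f_k)/k^2>0$, and \ref{second variation} shows that $E''(0)<0$ for $f=f_k$ and large $k$.
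\end{proof}

\begin{remark}\begin{itemize}
\item[(i)] The quantities $h(F)$, $\vol_*(F)$ and $\vht(F)$ are continuous under uniform convergence of $F$. So the inequalities for $h(F)$ in \ref{thm reversible}, \ref{thm main} and \ref{cor HT} also hold for continuous Finsler metrics with convex unit balls.
\item[(ii)] Two questions are not answered here. The first is whether hyperbolic metrics minimize $h(F)^n\vbh(F)$ among reversible Finsler metrics for $n\geq3$. Our argument depends on the order of minimal rays and does not apply there. The second is the exact infimum of $h(F)^2\vht(F)/|\chi(M)|$ over reversible metrics on an orientable surface. By \ref{cor HT} and \ref{pentagon} it lies between $5.09$ and $5.9$.
\end{itemize}\end{remark}

\begin{thebibliography}{12345}

\bibitem{AASS} A. Abbondandolo, M. R. R. Alves, M. Sa\u{g}lam, F. Schlenk -- \emph{Entropy collapse versus entropy rigidity for Reeb and Finsler flows}. Selecta Math. 29 (2023), arXiv:2103.01144.

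\bibitem{BCG} G. Besson, G. Courtois, S. Gallot -- \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}. Geom. Funct. Anal. 5 (1995), 731-799.

\bibitem{BN} J. Boland, F. Newberger -- \emph{Minimal entropy rigidity for Finsler manifolds of negative flag curvature}. Ergodic Theory Dynam. Systems 21 (2001), 13-23.

\bibitem{BI} D. Burago, S. Ivanov -- \emph{Minimality of planes in normed spaces}. Geom. Funct. Anal. 22 (2012), 627-638.

\bibitem{Bu} H. Busemann -- \emph{The isoperimetric problem in the Minkowski plane}. Amer. J. Math. 69 (1947), 863-871.

\bibitem{Co} G. Contreras -- \emph{Regularity of topological and metric entropy of hyperbolic flows}. Math. Z. 210 (1992), 97-111.

\bibitem{Cos} M. Cossarini -- \emph{Discrete surfaces with length and area and minimal fillings of the circle}. PhD thesis, IMPA (2018).

\bibitem{Fl} L. Flaminio -- \emph{Local entropy rigidity for hyperbolic manifolds}. Comm. Anal. Geom. 3 (1995), 555-596.

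\bibitem{GKOS} E. Glasmachers, G. Knieper, C. Ogouyandjou, J. P. Schr\"oder -- \emph{Topological entropy of minimal geodesics and volume growth on surfaces}. J. Mod. Dyn. 8 (2014), 75-91. Preprint version by the last three authors: arXiv:1308.2127.

\bibitem{Iv} S. Ivanov -- \emph{Filling minimality of Finslerian 2-discs}. Proc. Steklov Inst. Math. 273 (2011), 176-190.

\bibitem{Ka} A. Katok -- \emph{Entropy and closed geodesics}. Ergodic Theory Dynam. Systems 2 (1982), 339-365.

\bibitem{KKPW} A. Katok, G. Knieper, M. Pollicott, H. Weiss -- \emph{Differentiability and analyticity of topological entropy for Anosov and geodesic flows}. Invent. Math. 98 (1989), 581-597.

\bibitem{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on -- \emph{Canonical perturbation theory of Anosov systems and regularity results for the Livsic cohomology equation}. Ann. of Math. 123 (1986), 537-611.

\bibitem{Mah} K. Mahler -- \emph{Ein Minimalproblem f\"ur konvexe Polygone}. Mathematica (Zutphen) B 7 (1938), 118-127.

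\bibitem{Ma} A. Manning -- \emph{Topological entropy for geodesic flows}. Ann. of Math. 110 (1979), 567-573.

\bibitem{Mo} M. Morse -- \emph{A fundamental class of geodesics on any closed surface of genus greater than one}. Trans. Amer. Math. Soc. 26 (1924), 25-60.

\bibitem{PP} W. Parry, M. Pollicott -- \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}. Ast\'erisque 187-188 (1990).

\bibitem{Pa} S. J. Patterson -- \emph{The limit set of a Fuchsian group}. Acta Math. 136 (1976), 241-273.

\bibitem{Schn} R. Schneider -- \emph{Convex bodies: the Brunn--Minkowski theory}. Second edition, Cambridge University Press (2014).

\bibitem{Schr} J. P. Schr\"oder -- \emph{Minimal rays on surfaces of genus greater than one -- Part II}. arXiv:1409.1813 (2014).

\bibitem{Ve} P. Verovic -- \emph{Probl\`eme de l'entropie minimale pour les m\'etriques de Finsler}. Ergodic Theory Dynam. Systems 19 (1999), 1637-1654.

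\end{thebibliography}
\end{document}
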